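\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Anc}{Anc}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\newcommand{\by}[2]{\mathrel{\underset{#2}{#1}}}
\setlist[itemize]{label=$\vartriangleright$}
\title{Cuts and Anchors:\\[3pt]
Directed Reachability in $O(n^{0.172})$ Semi-Streaming Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
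We study single-source reachability in a directed graph on $n$ vertices
whose arcs are read from a stream, with memory nearly linear in $n$.
The best known algorithm makes $n^{1/3+o(1)}$ passes. We give a randomized
polynomial-time algorithm that uses $O(n\log^2n)$ bits and
\[
 n^{3-2\sqrt2+o(1)}=O(n^{0.172})
\]
passes. It also finds the strongly connected components and orders them
topologically. The exponent is below $1/4$, which breadth-first search
cannot beat with any shortcut set of linear size.
The method, BELAY, combines two ideas.
Stored searches from random vertices serve as cuts, after which only small
local subproblems remain. These searches are themselves computed with
variance reduction: only their difference from a known baseline is
propagated. We prove no lower bound, and the optimal number of passes
remains unknown.
\end{abstract}

\section{Introduction}\label{sec:intro}

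Given a directed graph $G$ on $n$ vertices and a vertex $s$, we wish to find
\[
 \{v:\ G\text{ contains a path from }s\text{ to }v\}.
\]
This is the most basic question about directed paths. Deciding it for one
target reduces to shortest paths, to maximum flow, and to bipartite
matching. For graphs too large to be stored, the standard model is
semi-streaming \citep{feigenbaum2005}. The algorithm has $n\log^{O(1)}n$
bits of memory and reads the list of arcs several times. Its cost is the
number of these passes.

For undirected graphs, one pass suffices. For directed graphs,
breadth-first search may need $n-1$ passes. The work of \citet{jls2019} on
parallel reachability reduced this to $n^{1/2+o(1)}$. Recently,
\citet{hlmt2026} obtained $n^{1/3+o(1)}$ passes for reachability and
shortest paths. In the other direction, $\Omega(\log n/\log\log n)$ passes
are necessary \citep{guruswami2016}, and $o(\sqrt{\log n})$ passes require
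almost quadratic memory \citep{chen2021}. Finding the right number of
passes is a long-standing open problem; see \citet{ghosh2026}, who relate
several other digraph problems to it.

\paragraph{The limit of shortcuts.}
A classical way to speed up a search is to add arcs of the transitive
closure, called shortcuts. A nearly linear number of them always suffices
to reduce the diameter to $n^{1/3}\log^{O(1)}n$ \citep{kogan2022}. However,
on some graphs any $O(n)$ shortcuts leave diameter $\Omega(n^{1/4})$
\citep{bodwin2023,vwxx2024}. A search that advances one arc per pass in
such a shortcut graph therefore needs $\Omega(n^{1/4})$ passes.
Can a semi-streaming algorithm go below $n^{1/3}$, or even below $n^{1/4}$?
We show that it can do both.

\paragraph{Notation.}
We write $u\leadsto v$ if there is a path, possibly of length zero, from
$u$ to $v$. Then $u\in\Anc(v)$ is an ancestor of $v$, and $v\in\Des(u)$ is a
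descendant of $u$. In a digraph $D$, the set of vertices reachable from $X$
is $\cl_D(X)$, the set of out-neighbors of $X$ is $N^+(X)$, and the
subgraph induced by $B$ is $D[B]$. A set is \emph{convex} if it contains
every path whose two ends it contains. The \emph{spread} of $D$ is
$\max_v|\Des(v)|$. Logarithms are binary.

\paragraph{Main result.}
By Theorem~\ref{thm:main}, the reachable set, the strongly connected
components, and a topological order of these components can be computed
with $O(n\log^2n)$ bits in
\[
 n^{\gamma+o(1)}\text{ passes},\qquad \gamma=3-2\sqrt2=0.1715\ldots
\]
The same bounds hold when the stream also deletes arcs. Unlike the result
of \citet{hlmt2026}, ours does not cover shortest paths.

\paragraph{Note on the subpolynomial factors.}
The term $o(1)$ is $O((\log\log n)^{-2})$. It tends to zero slowly, so the
improvement is asymptotic. The memory bound contains no such factor.

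\paragraph{Method.}
Our design resembles that of the method YETI of \citet{rudomanov2026} for sums
of convex $(L_0,L_1)$-smooth functions. That method measures the local
difficulty of the problem. Where it is low, a local subproblem is solved by
variance reduction, using gradients stored at an anchor point. Where it is
high, the difficulty itself yields a cut that localizes the solution.

In our setting, the difficulty of a vertex is its number of undecided
descendants. If reachable vertices have many of them on average, then many
vertices have many reachable ancestors. Such vertices are cut off by stored
searches from a few random \emph{anchors}. With about $K$ anchors, what
remains splits into instances that are about $K$ times smaller.
The main cost is then the anchor searches, and variance reduction makes
$k^2$ of them cost about as much as $k$. Both steps are applied
recursively. No theorem of that paper is used.

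\paragraph{Relation to known methods.}
Searching from sampled vertices goes back to \citet{ullman1991}, and
trade-offs between time and work for reachability were also studied by
\citet{spencer1997}. Splitting a digraph by its relation to random vertices
is central to \citet{fineman2018} and \citet{jls2019}. Our reduction to
acyclic graphs uses their decreasing random radii and their way of bounding
ball sizes. It is a form of directed low-diameter decomposition
\citep{bnw2022,ashvinkumar2024}; see \citet{haeupler2026} for more general
reductions to acyclic graphs. Minimum-rank labels are due to
\citet{cohen1997}. We recover sparse sets by standard random group testing
\citep{du2000}. Working with differences from a stored anchor is the
principle of SVRG \citep{johnson2013}. Our proofs do not depend on
\citet{hlmt2026}, and we claim no priority for ingredients that the two
approaches may share.

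\paragraph{Organization of the paper.}
Section~\ref{sec:setting} states the result.
Sections~\ref{sec:method}--\ref{sec:analysis} describe and analyze BELAY
for acyclic graphs with a known topological order.
Section~\ref{sec:general} removes this restriction.
The proofs of the lemmas are in Appendices~\ref{app:tools}--\ref{app:general},
and Appendix~\ref{app:table} tabulates the known bounds.

\section{Problem setting and main bounds}\label{sec:setting}

\begin{assumption}[stream]\label{asm:stream}
The vertex set is known and has at most $n$ elements. Each pass presents
all arcs of the graph in an arbitrary order.
\end{assumption}

\paragraph{Streaming model.}
The memory bound covers all stored data, including stored random bits and
the work space used between passes. We take $n$ larger than an absolute
constant, since smaller graphs can be stored. Let $\ell$ be the least power
of two with $\ell\ge20\log n$. An event is \emph{negligible} if its
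probability is at most $n^42^{-\ell}\le n^{-16}$.

\begin{theorem}[pass bound]\label{thm:main}
Under Assumption~\ref{asm:stream}, a randomized polynomial-time algorithm
computes, with probability at least $1-n^{-10}$, the strongly connected
components of $G$, a topological order of them, and $\cl_G(X)$ for a given
vertex set $X$. It uses $O(n\log^2n)$ bits and
\[
 n^{\gamma+O((\log\log n)^{-2})}
\]
passes, where $\gamma=3-2\sqrt2$.
\end{theorem}

Most of the work concerns graphs $H$ with one more property.

\begin{assumption}[known order]\label{asm:order}
The vertices of $H$ are numbered so that every arc leads to a larger number.
\end{assumption}

\section{The method BELAY}\label{sec:method}

Let Assumptions~\ref{asm:stream} and~\ref{asm:order} hold. We describe
searches in the forward direction. For a backward search, reverse the arcs
and the order. A \emph{block} is any set of vertices, ordered as in $H$.

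The parameters are powers of two $k_0,\dots,k_{m-1}$, chosen in
Lemma~\ref{lem:schedule}. We put
\begin{equation}\label{eq:parameters}
 k_m=1,\qquad \Lambda=k_0\cdots k_{m-1},\qquad
 V=\lfloor n/\Lambda^4\rfloor .
\end{equation}
They satisfy $\ell^6\le k_0\le\Lambda=n^{o(1)}$.

\begin{definition}[task and batch]
A task consists of a block $B$, a set $X\subseteq B$, and a direction. Its
answer is $\cl_{H[B]}(X)$, its size is $|B|$, and its spread is that of
$H[B]$. A batch is a list of tasks of total size at most $V$.
\end{definition}

The blocks in a batch may overlap. A single pass serves all the tasks.

\begin{definition}[query]
A query on an acyclic graph $D$ consists of a vertex set $X$ and a
partition $\mathcal Q$ of the vertices into convex sets. Let $D_{\mathcal Q}$
be $D$ without the arcs between different parts. The answer is
$\cl_{D_{\mathcal Q}}(X)$. A query on a block $B$ is a query on $H[B]$. The
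volume of a list of queries is the sum, over the queries, of the sizes of
their blocks.
\end{definition}

\begin{definition}[table]
A table of density $K$ for a block $B$ consists of $3\ell K$ independent
uniform vertices of $B$, called anchors, with their sets of ancestors and
descendants in $H[B]$.
\end{definition}

\paragraph{Sweeps.}
Cut a topological order of $H[A]$ into consecutive intervals
$B_1,B_2,\dots$, and let $U=\cl_{H[A]}(X)$. A path never returns to an
interval that it has left, so
\begin{equation}\label{eq:sweep}
 U\cap B_t=\cl_{H[B_t]}(X_t),\qquad
 X_t=B_t\cap\Bigl(X\cup N^+\bigl(U\cap(B_1\cup\dots\cup B_{t-1})\bigr)\Bigr).
\end{equation}
A \emph{sweep} finds $U$ by taking $t=1,2,\dots$ in turn. Step $t$ makes
one pass to find $X_t$ and one query on $B_t$ with the trivial partition.
Several sweeps can take their steps together, and the queries of a step
then form one list.

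\paragraph{Levels.}
The procedure \textsc{Solve}$(x)$, where $x$ is a power of two, answers a
batch of tasks of size at most $x$. For $x>\Lambda^2$, set
\begin{equation}\label{eq:levels}
 x_i=\frac{x}{k_0\cdots k_{i-1}}\quad(0\le i\le m),\qquad
 s_i=\frac{\ell x_{i+1}}{k_{i+1}^2}\quad(0\le i<m).
\end{equation}
All these numbers are powers of two, and $1\le s_i\le x/2$. Blocks of level
$i$ have at most $x_i$ vertices. For $1\le i<m$ they receive tables of
density $k_i^2$. Such a table is built by queries on blocks of level $i+1$.
Those queries are answered by calls to \textsc{Solve}$(s_i)$, as explained
in Section~\ref{sec:local}.

\begin{algorithm}[H]
\caption{BELAY}\label{alg:belay}
\begin{algorithmic}[1]
\Procedure{Solve}{$x$} \Comment{a batch of tasks of size $\le x$}
 \If{$x\le\Lambda^2$}
  \State run breadth-first search for $x$ passes and return
 \EndIf
 \State cut each block into intervals of $x_1$ vertices; run \Call{Table}{$1$} on them
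 \State answer all tasks by sweeps
\EndProcedure
\Statex
\Procedure{Table}{$i$} \Comment{blocks of level $i$, of total size $\le V$}
 \If{$i=m$}
  \State \Return \Comment{the last level has no tables}
 \EndIf
 \State draw $3\ell k_i^2$ anchors in each block
 \For{each of the two directions, in all blocks together}
  \State cut the block into intervals of $x_{i+1}$ vertices; run \Call{Table}{$i+1$} on them
  \State draw $k_i$ independent uniform \emph{probes}; find their descendants by sweeps
  \State let $g(v)$ be the number of probes that reach $v$
  \State sort the block by $g$, breaking ties by the topological order
  \State cut it into \emph{windows} at each change of $g$ and after every $x_{i+1}$ positions
  \State run \Call{Table}{$i+1$} on the windows
  \State find the descendants of the anchors window by window (Lemma~\ref{lem:window})
 \EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

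The last interval of a block may be shorter than the others. If a recursive
call would receive a task larger than its size bound, the method stops and
reports failure. Let $T(x)\ge1$ be the largest number of passes made by
\textsc{Solve}$(x)$, over all batches and all random choices.

\section{The local subproblem}\label{sec:local}

Let $D$ be an acyclic graph on a set $B$, and suppose that we know the
ancestors and descendants in $D$ of $3\ell K$ independent uniform anchors.
Divide the anchors into a group $P_0$ of size $2\ell K$ and groups
$P_1,\dots,P_\ell$ of size $K$. For a source set $X$, the following sets can
be computed without a pass:
\begin{equation}\label{eq:cuts}
 \begin{gathered}
 I=\bigcup\bigl\{\Des(p):p\in P_0,\ \Anc(p)\cap X\ne\varnothing\bigr\},
 \qquad C_1=B\setminus I,\\
 C_{j+1}=C_j\cap\bigcup_{p\in P_j\cap C_j}\Anc(p),\qquad
 Y_j=C_j\setminus C_{j+1}\qquad(1\le j\le\ell).
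 \end{gathered}
\end{equation}
The set $I$ is cut off as reachable. The layers $Y_j$ are the local
subproblems.

\begin{lemma}[cuts]\label{lem:cuts}
Let $D$ and $X$ be independent of the anchors, and let $U=\cl_D(X)$. Then
$I\subseteq U$, and each $C_j$ contains all ancestors of its vertices.
Outside a negligible event, $U\cap C_{\ell+1}=\varnothing$ and every $D[Y_j]$
has spread at most $\ell|B|/K$.
\end{lemma}

A layer may have many vertices. The next lemma shows that small spread is
almost as good as small size.

\begin{lemma}[tasks of small spread]\label{lem:spread}
Let $s$ be a power of two. A batch of tasks of spread at most $s$ can be
answered with $O(\ell^3)$ calls to \textsc{Solve}$(s)$ and $O(\ell^3)$ further
passes, outside at most $\ell$ negligible events per task.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:local}.

\begin{proposition}[cost of queries]\label{prop:queries}
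Let $0\le i<m$. Once \textsc{Table}$(i+1)$ has been run on some blocks, a
list of queries of volume $V'$ on these blocks can be answered in
\[
 O\bigl(\ell^4(1+V'/V)\,T(s_i)\bigr)
\]
passes. The answers are correct if the tables and the recursive calls are
correct and the events excluded in Lemmas~\ref{lem:cuts}
and~\ref{lem:spread} do not occur.
\end{proposition}

\begin{proof}
Pack the list greedily into groups of volume at most $V$. Two consecutive
groups have total volume above $V$, so there are at most $1+2V'/V$ groups.
We treat them one after another. If $i+1=m$, the parts of all queries in a
group form a batch of tasks of size at most $x_m\le s_i$, and one call
suffices.

Otherwise, consider a query $(X,\mathcal Q)$ on $B$, and let
$D=H[B]_{\mathcal Q}$. By convexity, $u\leadsto v$ in $D$ exactly when
$u\leadsto v$ in $H[B]$ and $u,v$ lie in one part. Hence the table of $B$
gives the ancestors and descendants of its anchors in $D$. Compute the
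sets~\eqref{eq:cuts} with $K=k_{i+1}^2$, and let $U=\cl_D(X)$.

A path that ends in $Y_j$ lies in $C_j$, and once it leaves $C_{j+1}$ it
does not return. Therefore
\[
 U\cap Y_j=\cl_{D[Y_j]}\Bigl(Y_j\cap\bigl(X\cup N_D^+(U\cap C_{j+1})\bigr)\Bigr).
\]
Starting from $U\cap C_{\ell+1}=\varnothing$, we find these sets for
$j=\ell,\dots,1$. For each $j$, one pass finds the sources. The sets
$Y_j\cap Q$, over all parts $Q$ of all queries in the group, then form a
batch of spread at most $s_i$, to which Lemma~\ref{lem:spread} applies.
Finally, $U=I\cup(U\cap C_1)$.
\end{proof}

\section{Variance reduction}\label{sec:vr}

Fix a block $A$ of level $i$, and write $k=k_i$. Let $p_1,\dots,p_N$ be its
anchors, where $N=3\ell k^2\le n$. Finding their descendants is the same as
finding the sets
\[
 F(v)=\{q:\ p_q\leadsto v\text{ in }H[A]\},\qquad v\in A.
\]
One sweep per anchor would create queries of volume $N|A|$. We reduce this
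to $O(\ell^4k|A|)$.

The probe count $g$ does not decrease along arcs, so the windows are
consecutive intervals of a topological order. There are at most $k$ changes
of $g$ and at most $k-1$ other cuts. Hence there are at most $2k$ windows.
Inside a window, $F$ changes little along paths.

\begin{lemma}[small differences]\label{lem:differences}
Put $\Delta=18\ell^2k$. Outside a negligible event,
\begin{equation}\label{eq:differences}
 |F(v)\setminus F(u)|\le\Delta
 \qquad\text{whenever $u\leadsto v$ in $H[A]$ and $g(u)=g(v)$.}
\end{equation}
\end{lemma}

If $c$ has no in-neighbor in its own window, then $F(c)$ is determined by
the earlier windows. We assign to each vertex $v$ such an ancestor $c$ and
write
\[
 F(v)=F(c)\cup\bigl(F(v)\setminus F(c)\bigr).
\]
The first term is a stored baseline. The second is sparse, so its elements
can share searches.

\begin{lemma}[processing a window]\label{lem:window}
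Suppose that~\eqref{eq:differences} holds and that $F$ is known on all
windows before $W$. Outside at most $\ell+1$ negligible events, $F$ can be
found on $W$ using $\ell+1$ passes and at most $2\ell$ successive lists, each
of at most $4\Delta\ell$ queries on $W$.
\end{lemma}

The proofs are in Appendix~\ref{app:vr}.

\section{Complexity bound for BELAY}\label{sec:analysis}

Level $i$ makes about $k_i$ recursive calls, on tasks that are smaller by a
factor of about
\[
 \Gamma_i=k_0\cdots k_i\,k_{i+1}^2 .
\]
We thus want $k_i\le\Gamma_i^a$ for all $i<m$, with $a$ as small as possible.
Three equal parameters already give $a=1/3$. More levels do better.

\begin{lemma}[choice of parameters]\label{lem:schedule}
There are $m\ge1$, powers of two $k_0,\dots,k_{m-1}$, and
$a=\gamma+O((\log\log n)^{-2})$ such that
\[
 4^m\le\ell,\qquad \log k_0\ge\sqrt{\log n},\qquad
 \log\Lambda=O(\log^{4/5}n),\qquad k_i\le2\Gamma_i^a\quad(0\le i<m).
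\]
\end{lemma}

The proof, given in Appendix~\ref{app:schedule}, solves a linear recurrence
with characteristic polynomial $2az^2-(1+a)z+1$. The number $\gamma$ is the
value of $a$ at which its roots become complex.

\begin{theorem}[graphs with a known order]\label{thm:ordered}
Under Assumptions~\ref{asm:stream} and~\ref{asm:order}, the set $\cl_H(X)$
can be computed with probability at least $1-n^{-13}$ in polynomial time,
using $O(n)$ bits and $n^{\gamma+O((\log\log n)^{-2})}$ passes.
\end{theorem}

\begin{proof}
Let $\Pi_i$ be the largest number of passes of \textsc{Table}$(i)$ inside
\textsc{Solve}$(x)$, so that $\Pi_m=0$. In each direction, the procedure
calls \textsc{Table}$(i+1)$ twice. The sweeps from the probes create at most
$k_i$ lists of total volume at most $k_iV$. The $t$-th windows of all blocks
are processed together. By Lemma~\ref{lem:window}, this creates at most
$4\ell k_i$ lists of total volume at most
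$8\Delta\ell^2V=O(\ell^4k_iV)$. There are $O(\ell k_i)$ other passes.
Proposition~\ref{prop:queries} now gives
\[
 \Pi_i\le4\Pi_{i+1}+O\bigl(\ell^8k_iT(s_i)\bigr),\qquad
 T(x)\le\Pi_1+O\bigl(\ell^4k_0T(s_0)\bigr).
\]
Since $4^m\le\ell$ and $s_i=\ell x/\Gamma_i$, for large $n$ and $x>\Lambda^2$
we obtain
\begin{equation}\label{eq:recurrence}
 T(x)\le\ell^{10}\max_{i<m}\,k_i\,T(\ell x/\Gamma_i).
\end{equation}

Put $\eta=12\log\ell/\log k_0$, so that $a+\eta\le1$ for large $n$. We prove
by induction that $T(x)\le\Lambda^2x^{a+\eta}$. This is clear for
$x\le\Lambda^2$. For larger $x$,
\[
 T(x)\by{\le}{(a)}
 \ell^{10}\max_{i<m}\,2\Gamma_i^a\,\Lambda^2\Bigl(\frac{\ell x}{\Gamma_i}\Bigr)^{a+\eta}
 \by{\le}{(b)}2\ell^{11}k_0^{-\eta}\Lambda^2x^{a+\eta}
 \le\Lambda^2x^{a+\eta}.
\]
Step (a) combines~\eqref{eq:recurrence}, Lemma~\ref{lem:schedule}, and the
induction hypothesis. Step (b) uses $\Gamma_i\ge k_0$.

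To search all of $H$, cut its order into at most $2\Lambda^4$ intervals of at
most $V$ vertices and use~\eqref{eq:sweep}. Each step is a batch with one
task, answered by \textsc{Solve}$(x)$ for the least power of two $x\ge V$.
The total is $O(\Lambda^6n^{a+\eta})$ passes. Both $\eta$ and
$\log\Lambda/\log n$ are $O((\log\log n)^{-2})$, which proves the pass bound.
Memory, time, and error probability are checked in
Appendix~\ref{app:resources}.
\end{proof}

\section{Extension to arbitrary digraphs}\label{sec:general}

An \emph{arrangement} of $G$ is an ordered partition of its vertices in
which every part lies inside a strongly connected component. An arc is
\emph{backward} if it leads from a later part to an earlier one. If the
parts are contracted and the backward arcs and loops are dropped, the
resulting graph satisfies Assumption~\ref{asm:order}. Its arcs can be
generated from the stream using $O(n\log n)$ bits.

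\begin{lemma}[removing backward arcs]\label{lem:general}
With probability at least $1-n^{-11}$, an arrangement without backward arcs
can be found using $O(\ell^7)$ runs of the algorithm of
Theorem~\ref{thm:ordered}, $O(\ell^7)$ further passes, $O(n\ell^2)$ bits, and
polynomial time.
\end{lemma}

The proof is in Appendix~\ref{app:general}. It repeatedly decomposes the
graph in the metric that counts backward arcs. Each decomposition halves
the expected number of such arcs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If an arrangement has no backward arcs, then every cycle lies in one part.
Its parts are therefore the strongly connected components, in a
topological order. Apply Lemma~\ref{lem:general}, and then apply
Theorem~\ref{thm:ordered} to the contracted graph to find $\cl_G(X)$.
\end{proof}

\paragraph{Streams with deletions.}
Every pass of the algorithm computes $O(n)$ bits. Each bit says whether the
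graph contains an arc with some property that was fixed before the pass.
A counter of insertions minus deletions of such arcs gives the same answer.
Thus Theorem~\ref{thm:main} also holds for a stream of insertions and
deletions that defines a simple digraph.

\section{Conclusion}\label{sec:conclusion}

Reachability, strongly connected components, and topological sorting can be
solved in $n^{3-2\sqrt2+o(1)}$ semi-streaming passes. So neither the
previous bound $n^{1/3+o(1)}$ nor the shortcut barrier $n^{1/4}$ is the true
complexity of these problems. The exponent $3-2\sqrt2$ comes from the
recurrence~\eqref{eq:recurrence}, and we have no evidence that it is optimal.

\subsection{Open questions}
\begin{enumerate}
\item \emph{The optimal exponent.} What is the least number of passes for
reachability with nearly linear memory? A cheaper way to compute many
anchor searches at once would directly improve the recurrence.
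\item \emph{Distances.} Does the same bound hold for shortest paths? Our cuts
use the fact that a reachable anchor settles all its descendants. For
distances, it only gives upper bounds.
\item \emph{Deterministic methods.} Can the random anchors, ranks, and tests
be replaced by deterministic choices without a polynomial loss?
\end{enumerate}

\clearpage
\appendix

\section{Probabilistic tools}\label{app:tools}

We use the following Chernoff bound: a sum $Z$ of independent indicators
satisfies $\Pr(Z\ge t)\le2^{-t}$ for $t\ge6\E Z$.

\subsection{Minimum-rank labels}

The construction is that of \citet{cohen1997}. Let $D$ be an acyclic graph
on at most $n$ vertices, and let $S$ contain an ancestor of every vertex.
Draw a uniform bijection $\pi:S\to\{0,\dots,|S|-1\}$ and put
\[
 \mu(v)=\min\{\pi(u):u\in S\cap\Anc(v)\}.
\]
The level sets of $\mu$ are called \emph{clusters}. The \emph{center} of the
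cluster of $v$ is $c(v)=\pi^{-1}(\mu(v))$.

\begin{lemma}[clusters]\label{lem:labels}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each cluster is convex and consists of descendants of its center.
\item Outside a negligible event, every pair $u\leadsto v$ is joined by a
path whose vertices split into at most $\ell$ consecutive segments, each
inside one cluster.
\item The labels $\mu$ can be found by at most $\ell$ successive queries on $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
\leavevmode
\begin{itemize}
\item The label does not increase along arcs. This gives convexity, and
$c(v)\leadsto v$ holds by definition.
\item Before drawing $\pi$, fix one path for each pair $u\leadsto v$. The sets
$S\cap\Anc(w)$ grow as $w$ moves along it. List $S\cap\Anc(v)$ so that each
of these sets is a prefix. The number of segments is at most the number $R$
of positions in the list at which $\pi$ attains a new minimum. These events
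are independent, and the $j$-th has probability $1/j$. Hence
\[
 \E2^R\le\prod_{j=1}^n\Bigl(1+\frac1j\Bigr)=n+1,\qquad
 \Pr(R>\ell)\le(n+1)2^{-\ell}.
\]
A union bound over the pairs proves (ii).
\item We find the binary digits of $\mu$, starting with the most significant.
Partition the vertices by the digits already known. The parts are convex
because $\mu$ is monotone. In the part $Q$ with prefix $w$, take as sources
the vertices $u\in S\cap Q$ for which $\pi(u)$ begins with $w0$. A vertex
$v\in Q$ reached from such a source has next digit $0$. Conversely, if its
next digit is $0$, then $c(v)$ is such a source, since $\mu(c(v))=\mu(v)$. It
reaches $v$ inside $Q$ by convexity. So one query gives the next digit of
every label.\qedhere
\end{itemize}
\end{proof}

\subsection{Recovering sparse sets}

\begin{lemma}[random tests]\label{lem:tests}
Fix at most $n$ subsets $E_v$ of a ground set of size at most $n$, each with
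$|E_v|\le\Delta$. Draw $4\Delta\ell$ independent \emph{tests} $Z$, each
containing every element independently with probability $1/(2\Delta)$.
Outside a negligible event, every $E_v$ is the complement of the union of
the tests that it does not meet.
\end{lemma}

\begin{proof}
That complement always contains $E_v$. For $q\notin E_v$, a test contains $q$
and misses $E_v$ with probability at least $\frac1{2\Delta}\cdot\frac12$. The
probability that no test does so is at most $e^{-\ell}$. There are at most
$n^2$ pairs $(v,q)$.
\end{proof}

\section{Proofs of the results on BELAY}

\subsection{The local subproblem}\label{app:local}

\begin{proof}[Proof of Lemma~\ref{lem:cuts}]
\leavevmode
\begin{itemize}
\item An anchor has an ancestor in $X$ exactly when it lies in $U$. Hence
$I\subseteq U$. The set $I$ is closed under descendants, so $C_1$ is closed
under ancestors. Unions and intersections preserve this property, so every
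$C_j$ has it.
\item Put $h=|B|/(2K)$. A vertex with more than $h$ ancestors in $U$ stays
outside $I$ with probability at most $(1-1/(2K))^{2\ell K}\le e^{-\ell}$.
Except with probability $ne^{-\ell}$, every vertex of $C_1$ therefore has at
most $h$ ancestors in $U$. Fix $P_0$ with this property.
\item Let $U_j=U\cap C_j$. Given $P_0,\dots,P_{j-1}$,
\[
 \E|U_{j+1}|
 \by{\le}{(a)}\frac K{|B|}\sum_{v\in U_j}|\Des(v)\cap C_j|
 \by{=}{(b)}\frac K{|B|}\sum_{w\in U_j}|\Anc(w)\cap U_j|
 \le\frac{Kh}{|B|}|U_j|=\frac{|U_j|}2 .
\]
Step (a) is a union bound over the anchors of $P_j$. Step (b) counts the
same pairs from the other end, using that descendants of $U$ lie in $U$.
Thus $\Pr(U_{\ell+1}\ne\varnothing)\le n2^{-\ell}$.
\item A vertex of $C_j$ enters $Y_j$ only if $P_j$ misses all its descendants
in $C_j$. If there are more than $\ell|B|/K$ of them, this has probability at
most $e^{-\ell}$. Summing over the vertices and over $j$, and adding the two
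earlier bounds, we get a total failure probability of at most
$n(\ell+2)2^{-\ell}$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
We describe one task $(B,X)$ with $|B|\ge2$. All tasks of the batch proceed
together. For $0\le j\le J=\lceil\log|B|\rceil$, cut $B$ into consecutive
intervals of $2^j$ vertices, and let $D_j$ consist of the arcs inside these
intervals. Apply Lemma~\ref{lem:labels} to each $D_j$, with $S=B$ and fresh
ranks. By (i), a cluster of $D_j$ lies in one interval and has at most $s$
vertices. The clusters of $D_0$ are single vertices.

Suppose that the clusters of $D_j$ are known and satisfy (ii). To answer a
query $(X',\mathcal Q)$ on $D_{j+1}$, mark $X'$ and repeat the following two
steps $2\ell$ times.
\begin{enumerate}
\item In each intersection of a cluster with a part of $\mathcal Q$, mark
everything reachable inside it from its marked vertices. These
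intersections partition $B$, so the whole batch needs one call to
\textsc{Solve}$(s)$.
\item In one pass, mark the out-neighbors of the marked vertices in
$(D_{j+1})_{\mathcal Q}$.
\end{enumerate}
Only vertices of the answer are marked. Conversely, let $u\in X'$ reach $v$
in $(D_{j+1})_{\mathcal Q}$. A path of $D_{j+1}$ contains at most one arc
outside $D_j$. Replace the subpaths before and after that arc by the paths
given by (ii). The new path has at most $2\ell$ segments, and it stays in the
part containing $u$ and $v$ by convexity. After $t$ repetitions its first
$t$ segments are marked. Hence $v$ is marked at the end.

By (iii), at most $\ell$ such queries give the clusters of $D_{j+1}$. The
task itself is a query on $D_J=H[B]$. In total there are $O(\ell^2)$ queries,
each with $2\ell$ calls and $2\ell$ passes.
\end{proof}

\subsection{Variance reduction}\label{app:vr}

\begin{proof}[Proof of Lemma~\ref{lem:differences}]
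Fix $u\leadsto v$ in $H[A]$, and let $L=\Anc(v)\setminus\Anc(u)$. The equality
$g(u)=g(v)$ means that $L$ contains no probe. If $|L|>\ell|A|/k$, this has
probability at most $e^{-\ell}$. Otherwise, $|F(v)\setminus F(u)|$ is binomial
with mean at most $N\ell/k=\Delta/6$. It then exceeds $\Delta$ with probability
at most $2^{-\Delta}\le2^{-\ell}$. A union bound over the pairs completes the
proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
\leavevmode
\begin{itemize}
\item In one pass, find the set $S$ of vertices of $W$ with no in-neighbor in
$W$. In the same pass compute, for $v\in W$,
\[
 F_0(v)=\{q:p_q=v\}\cup
 \bigcup\bigl\{F(u):(u,v)\text{ is an arc and $u$ is in an earlier window}\bigr\}.
\]
In the rest of the proof, $\leadsto$ refers to $H[W]$. By~\eqref{eq:sweep},
\begin{equation}\label{eq:F}
 F(v)=\bigcup_{u\leadsto v}F_0(u).
\end{equation}
In particular, $F(c)=F_0(c)$ is known for $c\in S$. Every vertex of the
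acyclic graph $H[W]$ has an ancestor in $S$. Compute the clusters of
Lemma~\ref{lem:labels} for $H[W]$ and $S$, using at most $\ell$ queries.
\item Start with $F'=F_0$ and perform $\ell$ rounds. A round consists of two
updates, each applied to all $v\in W$ at once:
\begin{align}
 F'(v)&\gets F(c(v))\cup\bigcup\bigl\{F'(u):u\leadsto v,\ c(u)=c(v)\bigr\},
 \label{eq:update-cluster}\\
 F'(v)&\gets F'(v)\cup\bigcup\bigl\{F'(u):(u,v)\text{ is an arc of }H[W]\bigr\}.
 \label{eq:update-pass}
\end{align}
Since $c(v)\leadsto v$, the inclusion $F'(v)\subseteq F(v)$ is preserved. The
sets $F'(v)$ never shrink. Each round carries $F_0(u)$ across one more
segment of the path from $u$ to $v$ given by Lemma~\ref{lem:labels}(ii).
By~\eqref{eq:F}, we have $F'=F$ at the end.
\item Update~\eqref{eq:update-pass} takes one pass.
For~\eqref{eq:update-cluster}, it is enough to find
\[
 E_v=\bigcup\bigl\{F'(u)\setminus F(c(u)):u\leadsto v,\ c(u)=c(v)\bigr\}.
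\]
This set lies in $F(v)\setminus F(c(v))$. The count $g$ is constant on $W$,
so $|E_v|\le\Delta$ by~\eqref{eq:differences}. Draw $4\Delta\ell$ fresh tests
$Z\subseteq\{1,\dots,N\}$. For each test, make the query on $W$ whose parts
are the clusters and whose source set is
\[
 \bigl\{u\in W:\bigl(F'(u)\setminus F(c(u))\bigr)\cap Z\ne\varnothing\bigr\}.
\]
The clusters are convex, so this is a valid query, and its answer is
$\{v:E_v\cap Z\ne\varnothing\}$. By Lemma~\ref{lem:tests}, these answers
determine all the sets $E_v$. Thus each round uses one list of
$4\Delta\ell$ queries.\qedhere
\end{itemize}
\end{proof}

\section{Completing the proof of the upper bound}

\subsection{Choice of parameters}\label{app:schedule}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
Put $M=\lfloor\frac14\log\log n\rfloor$, $\theta=\pi/M$, and
$b=\lceil\sqrt{\log n}\,\rceil$. The function $a\mapsto(1+a)/(2\sqrt{2a})$
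has negative derivative on $(0,1)$ and equals $1$ at $a=\gamma$. For large $n$
there is therefore $a=\gamma+O(\theta^2)$ with $a>\gamma$ and
\[
 \frac{1+a}{2\sqrt{2a}}=\cos\theta .
\]
Let $\rho=(2a)^{-1/2}<2$ and $\sigma_i=\rho^{i-1}\sin(i\theta)/\sin\theta$. Then
$\sigma_0=0$, $\sigma_1=1$, and
\[
 \sigma_{i+2}=2\rho\cos\theta\,\sigma_{i+1}-\rho^2\sigma_i
 =\frac{(1+a)\sigma_{i+1}-\sigma_i}{2a}.
\]
In terms of $d_i=\sigma_{i+1}-\sigma_i$, this reads
\begin{equation}\label{eq:linear}
 d_i=a\,(d_0+\dots+d_i+2d_{i+1}).
\end{equation}
Let $m$ be the first index with $d_m\le0$. Since $\sigma_M=0$, we have
$1\le m<M$. Set $k_i=2^{\lceil bd_i\rceil}$ for $i<m$. With $k_m=1$, the
inequality $\log k_i\ge bd_i$ holds for all $i\le m$. By~\eqref{eq:linear},
for $i<m$,
\[
 \log k_i\le1+bd_i\le1+a\log\Gamma_i .
\]
Further, $k_0=2^b$ and $4^m\le\sqrt{\log n}\le\ell$. Finally,
$|\sin(m\theta)|\le m\sin\theta$ gives
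\[
 \log\Lambda\le b\sigma_m+m\le bM2^M+M=O(\log^{4/5}n).\qedhere
\]
\end{proof}

\subsection{Memory, time, and error probability}\label{app:resources}

\paragraph{Memory and time.}
A call of \textsc{Table} works on blocks of total size at most $V$. Per
vertex of these blocks, it keeps $O(\ell^2\Lambda^2)$ bits for anchors, tables,
and the sets $F,F'$, and $O(\ell^4\Lambda^3)$ bits for the current tests and
queries. The other procedures keep $O(\ell)$ bits per unit of volume, apart
from the tables that they use. Each recursive call at least halves $x$, and
$m\le\ell$, so $O(\ell^2)$ procedures are active at any time. The total is
$O(\ell^6\Lambda^3V)=O(n)$ bits by~\eqref{eq:parameters}. The outermost sweep
adds $O(n)$ bits. Processing an arc and computing between two passes both
take polynomial time.

\paragraph{Error probability.}
Consider the ideal execution, in which every task, query, table, and
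decoded set receives its exact value. If none of the events excluded in
Lemmas~\ref{lem:cuts}, \ref{lem:differences}, \ref{lem:labels},
and~\ref{lem:tests} occurs in it, the actual execution coincides with it.

We check the independence that these lemmas require. Condition on the batch
given to a call of \textsc{Solve}; the random choices of that call are fresh.
\begin{itemize}
\item An exact answer does not depend on the table used to find it. Hence a
block of level $i+1$, and all queries on it, are determined by the batch and
by the anchors, probes, ranks, and tests of the enclosing blocks of levels at
most $i$. They are independent of the anchors of the block itself. So
Lemma~\ref{lem:cuts} applies to each query, although the table is reused.
\item The anchors and probes of a block are independent and uniform given the
block, as Lemma~\ref{lem:differences} requires.
\item Ranks and tests are drawn after the graphs and sets to which they
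apply have been determined, as Lemmas~\ref{lem:labels}
and~\ref{lem:tests} require.
\end{itemize}
There are at most $n$ passes, and $O(n)$ blocks, tasks, and queries are in
memory during each of them. Each such object accounts for $O(\ell)$
applications of the lemmas. Thus there are at most $n^3$ negligible events,
and the error probability is at most $n^{-13}$. This completes the proof of
Theorem~\ref{thm:ordered}.

\section{Reduction to graphs with a known order}\label{app:general}

\begin{proof}[Proof of Lemma~\ref{lem:general}]
Start with single vertices in any order and perform $\ell$ rounds. In each
round, contract the parts of the current arrangement. Give length $1$ to the
backward arcs and length $0$ to the others.

\begin{itemize}
\item \emph{One round.} We refine an ordered partition of the contracted graph
into \emph{classes}, each either active or finished. Initially there is one
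active class. Let $d(u,v)$ be the distance inside the current class. Put
$J=\lceil\log n\rceil$, $w=16\ell^2$, and $R_j=(J-j+1)w$.

At stage $j=0,\dots,J$, draw an integer $r$ uniformly from $(R_j-w,R_j]$.
Independently, make each vertex of an active class a \emph{pivot} with
probability $\beta_j=2^{j-J}$. For such a vertex $v$, let
\[
 \In(v)=\{\text{pivots }p:d(p,v)\le r\},\qquad
 \Out(v)=\{\text{pivots }p:d(v,p)\le r\}.
\]
Split each active class according to the pair $(\In,\Out)$. Put the new
classes in its place, in nondecreasing order of $|\In|-|\Out|$. A class with
$\In\cap\Out\ne\varnothing$ is finished. It lies in the strongly connected
component of any pivot in this intersection. Since $\beta_J=1$, all classes
are finished after the last stage. They form the next arrangement.
We first analyze this process with exact lists $\In$ and $\Out$.

\item \emph{Ball sizes.} We claim that, outside one negligible event per stage,
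every active vertex $v$ at the start of stage $j$ satisfies
\begin{equation}\label{eq:balls}
 |\{u:d(v,u)\le R_j\}|\le4\ell/\beta_j,\qquad
 |\{u:d(u,v)\le R_j\}|\le4\ell/\beta_j .
\end{equation}
For $j=0$ this follows from $1/\beta_0\ge n$. For the next stage, fix $r$ and
let $L=\{u:d(v,u)\le r\}$. For $p,u\in L$, say that $p$ \emph{removes} $u$ if
$d(u,p)>r$ or $d(p,u)\le r$. Suppose that such a $p$ is a pivot. If
$d(u,p)>r$, then $p\in\Out(v)\setminus\Out(u)$. Otherwise
$p\in\In(u)\cap\Out(u)$. In both cases $u$ does not share an active class
with $v$ afterwards.

Every vertex of $L$ removes itself. Of two distinct vertices of $L$, at least
one removes the other. So if $t\ge1$ vertices have fewer than $\ell/\beta_j$
removers each, then $t(t+1)/2<t\ell/\beta_j$, and
$t<2\ell/\beta_j=4\ell/\beta_{j+1}$. Each remaining vertex is removed by a pivot,
except with probability $e^{-\ell}$. Splitting a class does not decrease
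distances, and $R_{j+1}<r$. This proves the first bound for stage $j+1$. The
second is symmetric.

\item \emph{Backward arcs.} Call an arc $(u,v)$ inside an active class
\emph{safe} if $\In(u)\subseteq\In(v)$ and $\Out(u)\supseteq\Out(v)$. A safe arc
either stays inside a class or leads to a later class. In the second case,
later stages preserve its direction. Arcs of length $0$ are always safe. An
arc of length $1$ is unsafe only if some pivot $p$ has $d(p,u)=r$ or
$d(v,p)=r$. Under~\eqref{eq:balls}, this has probability at most
\[
 2\cdot\frac{4\ell}{\beta_j}\cdot\frac{\beta_j}{w}=\frac1{2\ell}.
\]
There are at most $\ell$ stages. Hence a round creates no new backward arc,
and the probability that~\eqref{eq:balls} holds throughout the round while a
given backward arc stays backward is at most $1/2$. The probability
that~\eqref{eq:balls} always holds and some backward arc survives $\ell$
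rounds is at most $n^22^{-\ell}$.

\item \emph{Computing the lists.} By~\eqref{eq:balls} and the Chernoff bound,
all lists have at most $24\ell$ elements outside a negligible event. By
Lemma~\ref{lem:tests}, it suffices to learn which lists meet each of
$96\ell^2$ tests $Z$. The list $\In(v)$ meets $Z$ exactly when $v$ is within
distance $r$ from a pivot in $Z$. We find these vertices, in all classes at
once, by $r+1$ runs of Theorem~\ref{thm:ordered} on the arcs of length $0$
inside classes. Between two runs, one pass follows the arcs of length $1$
inside classes. The lists $\Out$ are found in the reversed graph.
\end{itemize}

There are $\ell$ rounds, at most $\ell$ stages per round, and $O(\ell^2)$ tests
per stage, and $r=O(\ell^3)$. This gives $O(\ell^7)$ runs and passes. The tests,
their outcomes, and the lists of one stage occupy $O(n\ell^2)$ bits; we stop
and report failure if a decoded list is longer than $24\ell$. The total error
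probability is $O(\ell^7)n^{-13}+O(\ell^2)n^{-16}\le n^{-11}$.
\end{proof}

\section{Summary of known bounds}\label{app:table}

\begin{table}[H]
\centering\small
\caption{Directed reachability: passes with $n\log^{O(1)}n$ bits of memory.}
\smallskip
\begin{tabular}{@{}lll@{}}
\toprule
Method and work & Type & Bound\\
\midrule
Breadth-first search & deterministic & $O(n)$\\
\citet{jls2019} & upper bound & $n^{1/2+o(1)}$\\
\citet{hlmt2026}$^{\dagger}$ & upper bound & $n^{1/3+o(1)}$\\
\textbf{BELAY}, Theorem~\ref{thm:main} & randomized & $n^{3-2\sqrt2+o(1)}$\\
\midrule
\citet{guruswami2016} & lower bound & $\Omega(\log n/\log\log n)$\\
\citet{vwxx2024}$^{\ddagger}$ & restricted lower bound & $\Omega(n^{1/4})$\\
\bottomrule
\end{tabular}

\smallskip
\begin{minipage}{.9\linewidth}\footnotesize
$^{\dagger}$Also treats shortest paths.
$^{\ddagger}$A bound on the diameter after adding $O(n)$ shortcuts; see also
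\citet{bodwin2023}. It limits only searches that advance one arc per pass in
the resulting graph.
\end{minipage}
\end{table}

\end{document}
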